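\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand\Zz{\mathbb Z}
\newcommand\Rr{\mathbb R}
\newcommand\I{\mathcal I}
\newcommand\K{\mathcal K}
\newcommand\Mod{\mathrm{Mod}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\nc[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{The Johnson kernel is finitely presented in genus at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Johnson kernel of a closed orientable surface of genus at least 4 is finitely presented. We deduce the same for every term of the Johnson filtration and of the lower central series of the Torelli group.
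\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed orientable surface of genus $g$ and put $H=\mathrm H_1(\Sigma;\Zz)$. The \emph{Torelli group} $\I$ is the kernel of $\Mod(\Sigma)\to\Sp(H)$. The \emph{Johnson kernel} $\K<\I$ is generated by the Dehn twists about separating curves. For $g\geq3$ it is the kernel of the Johnson homomorphism $\tau:\I\to\bigwedge^3H/H$ \cite{J6,J2}.

In genus 2 the group $\K=\I$ is not finitely generated \cite{MM}. Johnson proved that $\I$ is finitely generated for $g\geq3$ \cite{J1}. For $\K$, Dimca--Papadima showed that the first Betti number is finite when $g\ge4$ \cite{DP}. Finite generation was then obtained by Ershov--He for $g\geq12$ \cite{EH} and by Church--Ershov--Putman for $g\geq4$ \cite{CEP}. Stylianakis treated surfaces with two boundary components \cite{St}. These results lead to the question of whether $\K$ is finitely presented, which we answer in the range of \cite{CEP}.

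\begin{maintheorem}\label{A}
If $g\geq4$, then $\K$ is finitely presented.
\end{maintheorem}

We show that every nonzero character of $\I$ lies in the invariant $\Sigma^2(\I)$. As in \cite{EH,CEP,St}, the symplectic group lets us put a character in general position. We then decompose $\I$ along separating curves and arcs, until the stabilizers have a central bounding pair map on which the character is nonzero. In genus 4 this process leaves two small subsurfaces, neither of which carries two independent commuting bounding pair maps. We treat them by fixed point arguments in ultrametric spaces (Lemmas \ref{genus2} and \ref{column}).

\subsection*{The Johnson filtration}
The $k$th term of the Johnson filtration contains the $k$th term $\gamma_k\I$ of the lower central series. Church--Ershov--Putman proved that both are finitely generated when $g$ is large compared with $k$ \cite{CEP}. Our bound on the genus does not depend on $k$.

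\begin{maintheorem}\label{B}
If $g\geq4$, then every subgroup of $\I$ that contains some $\gamma_k\I$ is finitely presented. In particular, this holds for all terms of the Johnson filtration.
\end{maintheorem}

\subsection*{The Torelli group}
The invariant $\Sigma^2(\I)$ is defined only if $\I$ is finitely presented. Gaifullin recently proved that $\mathrm H_2(\I;\Zz)$ is finitely generated for $g\geq3$ \cite{G1,G2}, and he lists finite presentability as open in \cite{G2}. We therefore prove the following first.

\begin{maintheorem}\label{C}
If $g\geq4$, then $\I$ is finitely presented.
\end{maintheorem}

The finite generation proofs in \cite{J1,St} exhibit a finitely generated subgroup that is normalized by the generators of the mapping class group. We apply this normalization argument to the relations of $\I$. Two ingredients come from Gaifullin \cite{G1}: the use of Dehn twists that are central in stabilizers of homologous curves, and the use of Tavgen's bounded generation theorem. The mapping class group acts on relations only up to bounded errors, and Section \ref{norm} shows how to control these errors. Our arguments give no explicit presentations, and we make no claim about genus 3.

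\subsection*{Notation}
We write $\langle\,,\rangle$ for the intersection form, $T_c$ for the Dehn twist about $c$, and $t_x$ for the transvection along $x\in H$. We abbreviate finitely generated and finitely presented by f.g.\ and f.p. Curves and arcs are taken up to isotopy. From now on $g\geq4$.

\subsection*{Outline of the paper}
Section \ref{prelim} collects known results and a gluing lemma. Section \ref{norm} gives a criterion for finite presentability, and Section \ref{torelli} uses it to prove Theorem \ref{C}. Section \ref{subs} studies subsurfaces. Theorems \ref{A} and \ref{B} are proved in Sections \ref{pA} and \ref{pB}.

\section{Characters and complexes}\label{prelim}

This section records the results that we quote, and explains how finiteness properties of kernels pass from stabilizers to a whole group.

\subsection{The Johnson homomorphism}
Put $U=\bigwedge^3H/H$. The map $\tau:\I\to U$ is onto and equivariant, and $[\I,\I]$ has finite index in its kernel $\K$ \cite{J6,J2}. The representation $\Hom(\I,\Rr)=\Hom(U,\Rr)$ of $\Sp(H)$ is irreducible. We use two values of $\tau$.
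\begin{itemize}
\item Let $c,c'$ be a bounding pair, and let $u_i,v_i$ be a symplectic basis for one side, modulo $[c]$. Then $\tau(T_cT_{c'}^{-1})=\pm[c]\wedge\sum u_i\wedge v_i$ \cite{J6}. This is nonzero in $U$, as both sides have positive genus.
\item Let $u,v$ be curves meeting twice in a four-holed sphere with boundary classes $z_1,\dots,z_4$. Then $[T_u,T_v]\in\I$ and $\tau([T_u,T_v])=\pm z_1\wedge z_2\wedge z_3$ \cite{Ch}.
\end{itemize}

\subsection{Complexes}
Let $Z$ be a compact connected oriented surface of genus $h$, with points $b_0,b_1$ on boundary components $\partial,\partial'$. Systems of arcs from $b_0$ to $b_1$, with disjoint interiors and connected complement, form a complex $\mathcal A(Z;\partial,\partial')$. It is $(2h-2)$-connected if $\partial=\partial'$, and $(2h-1)$-connected otherwise \cite{Ha,W2}. We write $\mathcal A(Z;\partial)$ in the first case. The stabilizer of a simplex in $\Mod(Z)$ fixes each arc and is the mapping class group of the cut surface.

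Given at least two punctures on a surface, the complex of all systems of arcs joining distinct punctures among them is contractible \cite[Proposition 3.3]{BF}. So is the complex of arcs from one puncture to a given nonempty set of other marked points, by the same surgery argument (see \cite[Section 2]{W1}).

The complex of separating curves of $\Sigma$ is simply connected for $g\geq4$ \cite{P,L}.

\subsection{BNSR invariants}
Let $\Lambda$ be f.p. The invariant $\Sigma^2(\Lambda)$ is an open, $\mathrm{Aut}(\Lambda)$-invariant subset of the sphere of nonzero real characters. A subgroup containing $[\Lambda,\Lambda]$ is f.p.\ if and only if all nonzero characters vanishing on it lie in $\Sigma^2(\Lambda)$ \cite{R,BR}.

Now let $\Lambda$ be f.g.\ and let $\chi:\Lambda\to\Zz$ be nonzero. A \emph{$\chi$-space} is an ultrametric space on which $\Lambda$ acts by similarities, with ratio function $\rho=e^{\chi}$ or $\rho=e^{-\chi}$, such that every $f$ with $\chi(f)\neq0$ has a fixed point $e(f)$. This point is unique, and
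\[ d(x,fx)=\max(1,\rho(f))\,d(x,e(f)),\qquad h\,e(f)=e(hfh^{-1}). \]

\begin{lemma}[\cite{BNS,B2}]\label{fix}
The kernel of $\chi$ is f.g.\ if and only if $\Lambda$ has a global fixed point in every $\chi$-space.
\end{lemma}

This restates Brown's description of $\Sigma^1$ by actions on trees with a fixed end. The points of the space are the lines toward that end.

\subsection{Gluing}
The following is a version, for actions that need not be cocompact, of an argument of Meinert \cite{Me}. Kernels always refer to a homomorphism $\chi$ to $\Zz$.

\begin{lemma}\label{elem}
\begin{enumerate}
\item If an f.p.\ group has a central element with $\chi\neq0$, then its kernel is f.p.
\item If $\Lambda$ has f.p.\ kernel and $r\in\ker\chi$ commutes with an element with $\chi\neq0$, then $\Lambda/\nc r$ has f.p.\ kernel.
\item Let $\Lambda$ be the fundamental group of a finite graph of groups, with edge maps not necessarily injective, and let $\chi$ be nonzero on all vertex and edge groups. If the vertex kernels are f.g., so is the kernel of $\Lambda$. If they are f.p.\ and the edge kernels are f.g., then the kernel of $\Lambda$ is f.p.
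\item A group with f.g.\ kernel is a quotient of an f.p.\ group with f.g.\ kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the kernel has finite index in the quotient by the central element. In (2) the conjugates of $r$ form finitely many classes under the kernel. In (3) the infinite cyclic cover of the graph of spaces is again a finite graph of spaces. For (4), take generators of the kernel and a generator $t$ modulo the kernel, and impose only the relations that describe conjugation by $t^{\pm1}$.
\end{proof}

\begin{lemma}\label{glue}
Let $\Gamma$ act without inversions on a simply connected simplicial complex $Y$, and let $\Delta\to\Gamma$ be a homomorphism with $\Delta$ f.p. We can make the following choices in order.
\begin{enumerate}
\item The homomorphism determines finitely many triangles $\sigma$. Choose $h_\sigma\in\Gamma$ fixing $\sigma$ pointwise.
\item This determines finitely many vertices $v$ and edges $e$, and maps $\Delta_e\to\Gamma_e$ from f.g.\ free groups. Factor these through f.p.\ groups $\Lambda_e\to\Gamma_e$.
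\item This determines maps $\Delta_v\to\Gamma_v$ from f.p.\ groups. Factor these through f.p.\ groups $\Lambda_v\to\Gamma_v$.
\end{enumerate}
Then $\Delta\to\Gamma$ factors through an f.p.\ group $\Lambda$ with the following property. If $\chi:\Gamma\to\Zz$ is nonzero on all $h_\sigma$, $\Lambda_e$, $\Lambda_v$, with f.g.\ kernels on the $\Lambda_e$ and f.p.\ kernels on the $\Lambda_v$, then its kernel on $\Lambda$ is f.p.
\end{lemma}

\begin{proof}
Let $\hat\Gamma$ be the fundamental group of the graph of groups for the action on $Y^{(1)}$. Then $\Gamma$ is the quotient of $\hat\Gamma$ by the boundary loops $r_\sigma$ of the triangles, and $h_\sigma$ has a lift commuting with $r_\sigma$. Only finitely many $r_\sigma$ are needed for the relations of $\Delta$. So there is an f.p.\ group $\Delta'\to\hat\Gamma$, containing these commuting pairs, such that $\Delta\to\Gamma$ factors through $\Delta'/\nc{r_\sigma}$.

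The presentation of $\Delta'$ involves a finite part of the standard presentation of $\hat\Gamma$. Hence $\Delta'\to\hat\Gamma$ factors through a finite graph of groups with f.g.\ free edge groups $\Delta_e$ and f.p.\ vertex groups. Amalgamating each vertex group with the adjacent $\Lambda_e$ over the $\Delta_e$ gives $\Delta_v$. Let $\Lambda$ be the fundamental group of the graph of groups $(\Lambda_v,\Lambda_e)$, modulo the $r_\sigma$. Apply Lemma \ref{elem}(3) and (2).
\end{proof}

\section{Normalizing relations}\label{norm}

Here we consider an extension $1\to N\to G\to Q\to1$ with $G$ f.p.\ and $N$ f.g., and give conditions under which $N$ is f.p.

\subsection{Lifts}
Fix a surjection $F\to N$ with $F$ f.g.\ free, and let $R$ be its kernel. The letter $J$ denotes a normal subgroup of $F$ contained in $R$. We call $J$ \emph{bounded} if it lies in the normal closure of a finite subset of $R$. We want to show that $R$ is bounded.

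A \emph{lift} of $q\in Q$ is an endomorphism $\phi$ of $F$ that covers conjugation by some preimage of $q$ in $G$. Write $\phi J$ for the normal closure of $\phi(J)$. Write $\phi\sim_J\psi$ if $\phi$ and $\psi$ agree as maps to $F/J$ up to an inner automorphism. Any two lifts of the same element are related in this way for some bounded $J$. If $\phi\sim_J\psi$, then for every lift $\theta$ and every $J'$,
\[ \phi\theta\sim_J\psi\theta,\qquad \theta\phi\sim_{\theta J}\theta\psi,\qquad \phi J'\subset(\psi J')J. \]

We use finite sets of letters $s^{\pm1}$ representing elements of $Q$. We choose lifts $\phi_s,\phi_{s^{-1}}$ covering mutually inverse elements of $G$, and define $\phi_w$ for a word $w$ by composition. Given a finite list of pairs of words $u,u'$ with equal values, there is a bounded $J_0$ such that
\begin{equation}\label{sub}
\phi_{w_1uw_2}\sim\phi_{w_1u'w_2}\quad\text{modulo }\phi_{w_1}J_0.
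\end{equation}
Thus the error caused by a substitution depends only on the \emph{prefix} $w_1$.

The next lemma is a form of the equivariant presentations studied in \cite{KP}.

\begin{lemma}\label{orbit}
If $Q$ is of type $F_3$ and the letters generate $Q$, then $R$ is generated by the subgroups $\phi_wJ$ for some bounded $J$.
\end{lemma}

\begin{proof}
Let $F'$ be free on the letters. For each relator $r$ in a finite presentation of $Q$, choose $f_r\in F$ with the same value in $G$. Let $\bar N$ be the quotient of $F$ by all $\phi_wJ$. For $J$ large and bounded, $F'$ acts on $\bar N$ by automorphisms, and the elements $f_r^{-1}r$ of $\bar N\rtimes F'$ centralize $\bar N$. Let $C$ be their normal closure. Since $G$ is f.p., we may also arrange that $(\bar N\rtimes F')/C=G$.

The kernel of $\bar N\to N$ is then $A=C\cap\bar N$, which is central in $C$. The quotient $C/A$ is the free group $R'=\ker(F'\to Q)$. So $0\to A\to C^{ab}\to (R')^{ab}\to0$ is an exact sequence of $Q$-modules. The middle module is f.g., and the last is f.p.\ because $Q$ is of type $F_3$. Hence $A$ is an f.g.\ module. Add its generators to $J$.
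\end{proof}

\begin{lemma}[Block trick]\label{block}
Fix a set of letters, not necessarily generating $Q$, and a bounded $J$. Let $J^{(n)}$ be generated by the $\phi_wJ$ with $|w|\leq n$, and suppose that $R=\bigcup J^{(n)}$. Suppose that for some $\ell$ the value of each word of length $\ell$ has a lift $\psi$ with $\psi J^{(n)}\subset J^{(n+\ell-1)}$ for all $n$. Then $R$ is bounded.
\end{lemma}

\begin{proof}
There are finitely many words $w$ of length $\ell$. So there is $d$ such that each $\phi_w$ agrees with its lift $\psi$ modulo $J^{(d)}$. Then $\phi_wJ^{(d)}\subset J^{(d+\ell-1)}$, which gives $J^{(d+\ell)}=J^{(d+\ell-1)}$. Each $J^{(n+1)}$ is determined by $J^{(n)}$ by the same rule, so the chain is constant from this point on.
\end{proof}

\begin{definition}
An f.g.\ subgroup $V<Q$ is \emph{tame} if, for every bounded $J$, the subgroups $\phi_wJ$ generate a bounded subgroup as $w$ runs over all words in generators of $V$. We call such words \emph{$V$-words}.
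\end{definition}

\begin{lemma}\label{tame}
Tameness does not depend on the generators or lifts, and it passes to f.g.\ subgroups. If $V=V'\langle v\rangle$, where $V'$ is normal and both $V'$ and $\langle v\rangle$ are tame, then $V$ is tame.
\end{lemma}

\begin{proof}
For the first claims, convert a word in new letters to a word in old letters from left to right. Every prefix in \eqref{sub} is then a word in the old letters.

For the last claim, convert a $V$-word from left to right to the form $wv^n$, with $w$ a $V'$-word. We only need to cancel $vv^{-1}$ and $v^{-1}v$, and to move letters of $V'$ left past $v^{\pm1}$. All prefixes have the form $w_1v^jw_2$ with $w_1,w_2$ being $V'$-words, so the total error is bounded.
\end{proof}

\subsection{Paths of primitive vectors}
Let $\mathcal X$ be the graph whose vertices are the primitive vectors of $H$ up to sign, with an edge when $\langle x,y\rangle=\pm1$.

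\begin{lemma}\label{paths}
There are finitely many $\Sp(H)$-orbits of cycles and a number $r$ with the following property. Every path of length $5$ in $\mathcal X$ can be changed to a path of length at most $4$ with the same endpoints, by moves across these cycles and across backtracks, through paths of length at most $r$.
\end{lemma}

\begin{proof}
Call a homotopy \emph{short} if it uses only such moves and paths of uniformly bounded length. The number of moves is unrestricted.

A \emph{square} consists of vectors $x,x',w,w'$ with $\langle x,w\rangle=\langle x,w'\rangle=\langle x',w\rangle=\langle x',w'\rangle=1$. We claim that $(x,w,x')$ is shortly homotopic to $(x,w',x')$. By inserting a backtrack, this is equivalent to the same claim for $(w,x,w')$ and $(w,x',w')$, at the cost of increasing the length bound by 2. Hence we may subdivide a square by a chain of any length from $w$ to $w'$, or from $x$ to $x'$, as long as we alternate between these operations boundedly often.

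Suppose first that $\langle x,x'\rangle=\langle w,w'\rangle=0$. Then $x'-x$ and $w'-w$ are orthogonal vectors in the orthogonal complement of $x,w$. They lie in a Lagrangian summand of that complement, with basis $e_1,\dots,e_{g-1}$. Subdivide the square into squares with steps $\pm e_i$. These form finitely many orbits, which we add to our list.

For a general square, let $A=\{y:\langle y,w\rangle=\langle y,w'\rangle=1\}$. There is a pair $e,f$ with $\langle e,f\rangle=1$ that is orthogonal to $x,w,w'$. Each $y\in A$ is orthogonal to its projection $\bar y\in A$ away from $e,f$. If $\langle\bar y,\bar y'\rangle=n$, then consecutive terms of
\[ y,\quad \bar y,\quad \bar y+e,\quad \bar y'-nf,\quad \bar y',\quad y' \]
are orthogonal, and all terms lie in $A$. So we may subdivide to get $\langle x,x'\rangle=0$, and then in the same way to get $\langle w,w'\rangle=0$. This proves the claim.

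If $x,x'$ form a basis of a summand, there is $w$ with $\langle x,w\rangle=\langle x',w\rangle=1$. By the claim, the path $[x,x']=(x,w,x')$ is well defined up to short homotopy. If $\langle x,x'\rangle=1$, take $w=x'-x$; after adding one orbit of triangles, the edge $(x,x')$ is shortly homotopic to $[x,x']$.

Now consider a path $x_0,\dots,x_5$, with signs chosen so that $\langle x_i,x_{i+1}\rangle=1$. The vectors with primitive image in $H/(\Zz x_i+\Zz x_{i+1})$ have density $1/\zeta(2g-2)>4/5$. So some $v$ has this property for all five values of $i$. Then $x_i,x_{i+1},v$ all pair to $1$ with a common vector, so $[x_i,x_{i+1}]$ is shortly homotopic to $[x_i,v][v,x_{i+1}]$. Cancelling backtracks leaves $[x_0,v][v,x_5]$.
\end{proof}

\subsection{The criterion}

\begin{proposition}\label{crit}
Let $Q=\Sp(H)$. If $\langle t_x\rangle$ is tame for every primitive $x$, then $N$ is f.p.
\end{proposition}

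\begin{proof}
Fix $a,b$ with $\langle a,b\rangle=1$, and let $H'$ be their orthogonal complement. Let $\sigma$ fix $H'$ and send $a\mapsto b\mapsto-a$. Put $L=\Sp(H')\times\langle\sigma^2\rangle$. The stabilizer of $\pm a$ is the f.p.\ group $P=L\ltimes V$, where $V$ is generated by $t_a$ and the elements $t_{a+e}t_e^{-1}$, for $e$ in a basis of $H'$. By Lemma \ref{tame}, each abelian group $\langle t_{a+e},t_e\rangle$ is tame, and then so is the nilpotent group $V$.

Our letters are generators of $L$, generators of $V$, and $\sigma^{\pm1}$; they generate $Q$. Define $J^{(n)}$ using $L$-words only, and put $J^{(\infty)}=\bigcup J^{(n)}$.

\smallskip\noindent\emph{Step 1: commutation.}
Let $u$ be a $V$-word or $\sigma^{\pm1}$, and let $h$ be a letter of $L$. Moving $h$ to the left gives $\phi_u\phi_h\sim_{J_1}\phi_h\phi_{u'}$, with $u'$ of the same kind as $u$. Since $V$ is tame, $J_1$ is bounded and independent of $u$. By induction on $n$, for each bounded $J$ there is a bounded $J'$ with
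\begin{equation}\label{comm}
\phi_uJ^{(n)}\subset J'^{(n)}\quad\text{for all such $u$ and all $n$.}
\end{equation}
Similarly, every $P$-word can be converted to an $L$-word followed by a $V$-word, modulo $J_1^{(\infty)}$. Define the \emph{width} of a word as its number of letters $\sigma^{\pm1}$. It follows that for each $r$ and each bounded $J$, there is a bounded $J'$ with $\phi_wJ\subset J'^{(\infty)}$ for all $w$ of width at most $r$.

\smallskip\noindent\emph{Step 2: $R=J^{(\infty)}$ for some bounded $J$.}
A word $p_0\sigma^{\pm1}p_1\cdots\sigma^{\pm1}p_k$, with $p_i$ being $P$-words, traces a path of length $k$ in $\mathcal X$ from $\pm a$. Its $i$th vertex is $\pm p_0\sigma^{\pm1}\cdots p_{i-1}\sigma^{\pm1}a$. Given a path from $\pm a$ and an element $q$ taking $\pm a$ to its endpoint, some word with value $q$ traces that path.

The stabilizer of the pair $(\pm a,\pm b)$ is $L$, and it commutes with $\sigma$. So two words with the same path and the same value differ by substitutions from a finite list that preserve width. These are the relations of $P$, the commutation of $\sigma$ with $L$, and $\sigma^{-1}=\sigma\cdot\sigma^{-2}$. Each orbit of moves in Lemma \ref{paths} is then realized by one more substitution.

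By Lemma \ref{paths}, \eqref{sub} and Step 1, there is a bounded $J_2$ such that every word of width at most 5 is equivalent modulo $J_2^{(\infty)}$ to a word of width at most 4 with the same value. Appending a letter on the right preserves this equivalence. By induction on length, \emph{every} word is equivalent modulo $J_2^{(\infty)}$ to a word of width at most 4. Since $Q$ is of type $F_3$, Lemma \ref{orbit} and Step 1 complete the step.

\smallskip\noindent\emph{Step 3: conclusion.}
Take $J$ from Step 2. The group $J'$ in \eqref{comm} is bounded, so it lies in some $J^{(c)}$. Hence $\phi_uJ^{(n)}\subset J^{(n+c)}$ for all $u$ and $n$.

By Tavgen's theorem, $Q=\langle t_{x_1}\rangle\cdots\langle t_{x_m}\rangle$ for some $x_1,\dots,x_m$ (\cite{T}; see \cite{G1} for this form). Each factor is conjugate into $V$ by a fixed word. So there is $c'$ such that every $q\in Q$ has a lift $\psi$ with $\psi J^{(n)}\subset J^{(n+c')}$ for all $n$. Apply Lemma \ref{block} with $\ell=c'+1$.
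\end{proof}

\section{Proof of Theorem \ref{C}}\label{torelli}

Fix a primitive $x\in H$. The complex $\mathcal C_x$ of homologous curves is spanned by the curves in the class $x$. Minahan proved that it is $(g-3)$-acyclic \cite{Mi}. We need it to be simply connected, and we use the Morse function of Hatcher--Margalit \cite{HM}, as he does.

\subsection{Descending links}
The complex of cycles $\mathcal B$ consists of the positively weighted oriented multicurves that represent $x$ and have no null-homologous submulticurve. It is a contractible polyhedral complex \cite{BBM,HM}. The dimension of the cell of a multicurve $M$ is one less than the number of components of $\Sigma\setminus M$. The sum of the weights $W$ is affine on cells and integral on vertices, and $\mathcal C_x=W^{-1}(1)$.

Let $\mathcal B_n$ be the union of the cells on which $W\leq n$. By PL Morse theory (see \cite{Mi}), $\mathcal B_n$ is obtained from $\mathcal B_{n-1}$, up to homotopy, by coning off $\partial\sigma*D(\sigma)$ for each cell $\sigma$ on which $W\equiv n$, in order of dimension. Here $D(\sigma)$ is the descending link.

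Let $M$ be the multicurve of $\sigma$, and let $Z$ be a component of $\Sigma\setminus M$, of genus $h$. Since $W$ is constant on $\sigma$, the surface $Z$ has $r$ incoming boundary circles $p_i$ and $r$ outgoing ones $q_i$, for some $r$. A cell containing $\sigma$ is obtained by adding curves. The extremal rays of its cone transverse to $\sigma$ are given by \emph{bonds}. A bond is a multicurve $\delta$ that cuts some $Z$ into two connected pieces and is directed from the first piece $Z'$ to the second. Along this ray, $W$ changes at the rate
\[ |\delta|+\#\{q_i\subset Z'\}-\#\{p_i\subset Z'\}. \]

Let $D(Z)$ be the complex of directed multicurves in $Z$ that are unions of bonds and whose bonds all have negative rate. Adding such multicurves to $M$ creates no null-homologous submulticurve, because that would give a direction of positive rate. So $D(\sigma)$ is the join of the complexes $D(Z)$.

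A \emph{$p$-arc} is an arc joining two distinct $p_i$. We identify it with the boundary of a neighborhood of the arc and the two circles, which is a vertex of $D(Z)$. We define $q$-arcs in the same way. In particular $D(Z)$ is nonempty if $r\geq2$.

\begin{lemma}\label{desc}
If $r\geq2$ and $(h,r)\neq(0,2)$, then $D(Z)$ is connected. If also $(h,r)\ne(1,2)$, then it is simply connected.
\end{lemma}

\begin{proof}
Every cell of $D(Z)$ has a complementary piece that none of its curves enters. The rate formula shows that this piece contains two $p_i$, so some $p$-arc is compatible with the cell. Now let $\delta$ be a vertex. The $p$-arcs and $q$-arcs compatible with $\delta$ form a connected bipartite graph under disjointness, since every $p$-arc before $\delta$ is disjoint from every $q$-arc after $\delta$. Hence every vertex is connected to a $p$-arc, and every loop is homotopic to one that alternates between $p$-arcs and $q$-arcs.

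We will map the 1-skeleton of a simply connected complex $\mathcal A$ of $p$-arcs to $D(Z)$, sending each vertex to its $p$-arc. Except when $(h,r)=(1,2)$, the map will have the following property:
\begin{itemize}
\item[$(*)$] if a $q$-arc $\beta$ is disjoint from an edge $(\alpha,\alpha')$, then the image of the edge is homotopic to the path $(\alpha,\beta,\alpha')$.
\end{itemize}
The arcs of $\mathcal A$ disjoint from a fixed $\beta$ form a connected complex. So $(*)$ implies that every alternating loop comes from a loop in $\mathcal A$. It then suffices to extend the map over triangles, and $(*)$ does this for each triangle disjoint from a $q$-arc.

\smallskip\noindent\emph{Case $r=2$.}
Take $\mathcal A=\mathcal A(Z;p_1,p_2)$. Every simplex is disjoint from a $q$-arc $\beta$, and we send an edge to $(\alpha,\beta,\alpha')$. This proves connectivity for $h\geq1$.

Let $h\geq2$. Any two choices of $\beta$ are joined by a chain in which consecutive arcs $\beta,\beta'$ have disjoint interiors and $\alpha\cup\alpha'\cup\beta\cup\beta'$ has connected complement. A third $p$-arc joining the two sides of $\alpha\cup\alpha'$ then gives a subsurface of genus one. Its new boundary curve is a vertex adjacent to all four arcs. This proves $(*)$.

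\smallskip\noindent\emph{Case $r\geq3$.}
Regard the $p_i$ as punctures, and let $\mathcal A$ be the contractible complex of all systems of $p$-arcs. A system with at most one cycle has at most two complementary components, so it is disjoint from a $q$-arc.

If $\alpha,\alpha'$ have no common endpoint, they span an edge of $D(Z)$. If they have exactly one, join them through the boundary of a neighborhood of $\alpha\cup\alpha'$. Property $(*)$ holds for these edges. Hence every triangle whose three arcs have different pairs of endpoints is filled.

Suppose that $\alpha,\alpha'$ both join $p_1$ to $p_2$. Fix a third puncture $p_3$, and join $\alpha$ to $\alpha'$ through an arc $\alpha''$ that runs from $p_3$ to $p_1$ or $p_2$ and misses both. Any two such arcs are connected by a chain in which consecutive arcs have disjoint interiors. We may assume that they end alternately at $p_1$ and $p_2$. Indeed, if two consecutive arcs end at $p_1$, then each region into which they cut their component touches $p_3$, and we can insert an arc to $p_2$. The filled triangles now show that the homotopy class does not depend on $\alpha''$. Choosing $\alpha''$ disjoint from $\beta$ gives $(*)$.

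The only triangles with more than one cycle consist of three arcs with the same endpoints. An arc $\alpha''$ missing all three subdivides such a triangle into three filled ones.
\end{proof}

\begin{proposition}\label{Cx}
The complex $\mathcal C_x$ is simply connected.
\end{proposition}

\begin{proof}
We show that $\mathcal B_{n-1}\to\mathcal B_n$ is bijective on $\pi_0$ and $\pi_1$ for $n\geq2$. Each new cell $\sigma$ has a component with $r\geq2$, so $D(\sigma)\neq\emptyset$. If $\dim\sigma\geq2$, then $\partial\sigma*D(\sigma)$ is therefore simply connected. For a vertex we have $h+r=g\geq4$, and Lemma \ref{desc} applies. For an edge, $D(\sigma)$ is connected unless the two components have $(h,r)=(0,2)$ and $(g-2,1)$.

Let $e$ be such an exceptional edge, and add it after the non-exceptional ones. Its second component has genus at least 2, so it can be split into two pieces of positive genus by a curve homologous to its boundary circles. This gives a triangle of level $n$ with sides $e,e',e''$, where $e'$ and $e''$ are not exceptional. For $\delta,\delta'\in D(e)$, the loop $\partial e*\{\delta,\delta'\}$ bounds the disc $(e'\cup e'')*\{\delta,\delta'\}$, which is already present. So adding $e$ does not change $\pi_1$.
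\end{proof}

\subsection{Tameness of transvections}

\begin{proof}[Proof of Theorem \ref{C}]
We apply Proposition \ref{crit} to $G=\Mod(\Sigma)$ and $N=\I$. Let $\Gamma$ be the preimage of $\langle t_x\rangle$, with its homomorphism $\chi$ onto $\Zz$. It acts on $\mathcal C_x$ without inversions, since it acts trivially on $x^\perp/x$. The twist about any curve of a simplex is central in the pointwise stabilizer, and has $\chi\neq0$. Use these twists as the $h_\sigma$ in Lemma \ref{glue}, and take $\Lambda_e=\Delta_e\times\Zz$ and $\Lambda_v=\Delta_v\times\Zz$. It follows that every map from an f.p.\ group to $\Gamma$ factors through a group with f.p.\ kernel.

Let $S\subset R$ be finite, and let $\phi_\pm$ be the lifts of $t_x^{\pm1}$. Consider the f.p.\ group
\[ \Delta=\langle F,t\mid S,\ t^{\pm1}yt^{\mp1}=\phi_\pm(y)\text{ for $y$ in a basis of $F$}\rangle, \]
which maps to $\Gamma$. All $\phi_w(S)$, for words $w$ in $t_x^{\pm1}$, are trivial in $\Delta$. So they are killed by a factorization $F\to\Theta\to\I$ with $\Theta$ f.p.

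The kernel of $F\to\Theta$ is bounded. To see this, express the images in $\I$ of the generators of $\Theta$ by elements of $F$. Modulo finitely many elements of $R$, this defines a map from $\Theta$ whose composite with $F\to\Theta$ is the quotient map. Hence $\langle t_x\rangle$ is tame.
\end{proof}

\section{Subsurfaces and generic characters}\label{subs}

We now study kernels of characters $\chi:U\to\Zz$, viewed as characters of groups that map to $\I$. A statement holds for \emph{generic} $\chi$ if there is a finite set $\Phi\subset U\setminus\{0\}$ such that it holds whenever $\chi$ is nonzero on each element of $\Phi$.

\subsection{Good groups}

\begin{definition}
A group $A$ with a homomorphism to $\I$ is
\begin{itemize}
\item \emph{$0$-good} if $\tau(A)\neq0$, and \emph{centered} if it has a central element with $\tau\neq0$;
\item \emph{$1$-good} if each finite subset lies, for generic $\chi$, in an f.g.\ subgroup on which $\chi$ is nonzero with f.g.\ kernel;
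\item \emph{uniformly $1$-good} if each finite subset lies in the image of a single f.p.\ group on which generic $\chi$ is nonzero with f.g.\ kernel;
\item \emph{$2$-good} if each map from an f.p.\ group to $A$ factors, for generic $\chi$, through an f.p.\ group on which $\chi$ is nonzero with f.p.\ kernel.
\end{itemize}
The set $\Phi$ may depend on the finite subset or on the map. Except in the uniform case, the intermediate group may depend on $\chi$.
\end{definition}

\begin{lemma}\label{good}
Let $A$ act without inversions on a connected simplicial complex $Y$, with $0$-good edge stabilizers.
\begin{enumerate}
\item If the vertex stabilizers are $1$-good, so is $A$. If they are centered, then $A$ is uniformly $1$-good, hence $1$-good.
\item Let $Y$ be simply connected, with $0$-good pointwise stabilizers of triangles. Then $A$ is $2$-good in each of the following cases:
\begin{enumerate}
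\item vertex stabilizers are centered and edge stabilizers are $1$-good;
\item vertex stabilizers are $2$-good and edge stabilizers are uniformly $1$-good.
\end{enumerate}
\end{enumerate}
Moreover, a group with a $1$-good normal subgroup is $1$-good.
\end{lemma}

\begin{proof}
(1) A finite subset lies in the image of a finite graph of groups with f.g.\ vertex groups and cyclic edge groups on which $\tau\neq0$. For generic $\chi$, enlarge the vertex groups and apply Lemma \ref{elem}(3). In the centered case, we can take each vertex group to be the product of a free group with $\Zz$, independently of $\chi$.

(2) Apply Lemma \ref{glue}, with $\tau(h_\sigma)\neq0$. In case (a), the vertices and the groups $\Delta_e$ are fixed before $\chi$ is chosen. For generic $\chi$ we obtain $\Lambda_e$ from Lemma \ref{elem}(4), and we take $\Lambda_v=\Delta_v\times\Zz$. In case (b), the groups $\Lambda_e$, and hence the groups $\Delta_v$, are fixed before $\chi$ is chosen.

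For the last claim, let $B$ be the normal subgroup and $S$ a finite subset of the whole group. Choose $f\in B$ with $\tau(f)\neq0$. For generic $\chi$, there is an f.g.\ subgroup $B'<B$ with f.g.\ kernel that contains $f$ and all $sfs^{-1}$, $s\in S$. In a $\chi$-space for $\langle B',S\rangle$, the group $B'$ fixes a point. This point is $e(f)=e(sfs^{-1})$, so $S$ fixes it too. Apply Lemma \ref{fix}.
\end{proof}

For a subsurface $Z\subset\Sigma$, let $\I(Z)$ be the group of elements of $\I$ supported in $Z$. We say that $Z$ has \emph{type $(h,b)$} if it is connected of genus $h$ with $b$ boundary components, and its complement is connected of positive genus. The two values of $\tau$ in Section \ref{prelim} show that
\begin{equation}\label{zero}
\I(Z)\text{ is $0$-good if }h\geq2,\text{ or }h\geq1\text{ and }b\geq2,\text{ or }b\geq4.
\end{equation}

\subsection{Genus two with one boundary component}

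\begin{lemma}\label{genus2}
If $Z$ has type $(2,1)$, then $\I(Z)$ is $1$-good.
\end{lemma}

\begin{proof}
The boundary twist is central and lies in $\K$, so we may divide by it. The quotient is the Torelli group of a once-marked surface of genus 2. It is a normal subgroup of $\mathrm{Aut}(\pi)$ containing the inner automorphisms $\pi$, where
\[ \pi=\langle a_1,a_2,g_1,g_2\mid a_1a_2=a_1'a_2'\rangle,\qquad a_i'=g_ia_ig_i^{-1}. \]
Put $a=a_1a_2$. The loops $a_1,a_2,a$ are simple and nonseparating, so they give bounding pair maps. Assume that $\chi$ is nonzero on all three.

Put $w=a_1'^{-1}a_1=a_2'a_2^{-1}$. Let $T$ be the separating twist that fixes $a_1,g_1$ and conjugates $a_2,g_2$ by $w$. Let $\varphi$ be the automorphism that fixes $a_i$ and sends $g_i$ to $ag_i$. Then $T_n=\varphi^nT\varphi^{-n}$ is a separating twist. It fixes $a_1$ and conjugates $a_2$ by
\[ w_n=a^na_1'^{-1}a^{-n}a_1. \]
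Let $T_n'$ be the conjugate of $T_n$ by the automorphism $a_i\mapsto a_i'$, $g_i\mapsto g_i^{-1}$. This automorphism exchanges $a_i$ and $a_i'$ and fixes $a$.

Consider a $\chi$-space for a group containing $\pi$, $T_{\pm n}$ and $T'_{\pm n}$. Put
\[ x=e(a_1),\quad y=e(a_2),\quad x'=e(a_1'),\quad y'=e(a_2'),\quad z=e(a). \]
Let $D$ and $D'$ be the diameters of $\{x,y,z\}$ and $\{x',y',z\}$. Choose the sign of $n$ so that $\rho(a)^n>1$.

The elements $T_n$ and $w_n$ are isometries, with $T_nx=x$ and $T_ny=w_ny$. Hence $d(x,w_ny)=d(x,y)$, and so $d(x,w_nx)\leq D$. Now $w_nx$ is the image of $x$ under $a^na_1'^{-1}a^{-n}$, whose fixed point is $a^nx'$. So $d(x,a^nx')\leq D$, and therefore
\[ \rho(a)^nd(z,x')=d(z,a^nx')\leq D. \]
Since $a_2'=a_1'^{-1}a$, we have $d(z,y')\leq d(z,a_1'^{-1}z)\leq C\,d(z,x')$, where $C\geq1$ depends only on $\chi$. Thus $\rho(a)^nD'\leq CD$. By symmetry, $\rho(a)^nD\leq CD'$.

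Take $|n|$ so large that $\rho(a)^n>C$. Then $D=D'=0$. The resulting point is fixed by the $a_i$, and also by the $g_i$, because $g_ie(a_i)=e(a_i')$. As $\pi$ is normal and its fixed point is unique, the whole group fixes it. By Lemma \ref{fix}, every f.g.\ subgroup containing $\pi$, $T_{\pm n}$ and $T'_{\pm n}$ has f.g.\ kernel.
\end{proof}

\subsection{Genus one with three boundary components}

\begin{lemma}\label{column}
Let $Z$ have type $(1,3)$, and let $y$ be a curve that does not separate $Z$. Then the stabilizer $A$ of $y$ in $\I(Z)$ is $1$-good.
\end{lemma}

\begin{proof}
Let $z_1,z_2,z_3$ be the boundary components. We assume that $\chi([z_1]\wedge[z_2]\wedge[y])\neq0$.

\smallskip\noindent\emph{Step 1: relations.}
No nontrivial product of boundary twists lies in $\I$. So $A$ embeds in the mapping class group of the torus with punctures $z_1,z_2,z_3$. Pushing $z_3$ in the annulus complementary to $y$ gives a free group $\langle a,X,Y\rangle$. Here $a$ is parallel to $y$, the loops $X,Y$ encircle $z_1,z_2$, and $aXY$ is parallel to the other boundary circle of the annulus.

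Let $\Pi$ be the normal closure of $X$ and $Y$ in this free group. The elements $X$ and $Y$ are bounding pair maps, with classes $[z_2]$ and $[z_1]$. So $\Pi$ is a normal subgroup of $A$.

Let $m\in A$ be the bounding pair map given by the curve around an arc from $z_1$ to $z_2$ that misses $y$ and the loops $a$ and $XY$. It commutes with $a$ and $XY$. The push $XY$ is the product of $m^{\pm1}$ with a separating twist. A Dehn twist about the curve parallel to $c=aX$ fixes $a$ and $X$, and conjugates $Y$ by $c$. Let $m_k$ be the conjugate of $m$ by the $k$th power of this twist, and put
\[ E_k=Xc^kYc^{-k},\qquad E_{k,l}=a^lE_ka^{-l},\qquad X_l=a^lXa^{-l}. \]
Then $m_k$ commutes with every $E_{k,l}$, and $\chi(E_{k,l})=\pm\chi(m_k)$ is independent of $l$. For each fixed $k$, the elements $X_l$ and $E_{k,l}$ generate $\Pi$. Substituting the definitions gives
\begin{equation}\label{web}
X_lE_{k,l+1}=E_{k+1,l}X_{l+1}.
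\end{equation}

We have $\tau(X)=\pm[z_2]\wedge[y]\wedge[y^*]$ for a curve $y^*$ meeting $y$ once. The push along $a$ fixes $[y]$ and the $[z_i]$, and sends $[y^*]$ to $[y^*]\pm[z_3]$. Hence $\chi(X_l)=\chi(X)+l\kappa$, where $\kappa=\pm\chi([z_1]\wedge[z_2]\wedge[y])\neq0$. By \eqref{web}, $\chi(E_k)=\chi(E_0)-k\kappa$.

\smallskip\noindent\emph{Step 2: a fixed point.}
Consider a $\chi$-space for a group containing the elements used below. Put $\mu_l=\rho(X_l)$ and $\theta=\mu_{l+1}/\mu_l\neq1$. The second index of $E_{k,l}$ will play no role. The form of \eqref{web} is unchanged if we replace $X_l$ by $X_{-l}$ and invert the elements $E$. So we may assume $\theta>1$.

Choose $k$ with $\rho(E_{k-1})<1$, and put $\epsilon=\rho(E_k)<1$. Then $\rho(E_{k+1})=\epsilon/\theta$. For $j=k-1,k,k+1$, all the $E_{j,l}$ have the same fixed point $e(m_j)$. Put
\[ o=e(m_k),\qquad s_l=d(o,X_lo),\qquad r=d(o,E_{k+1,l}o),\qquad r'=d(o,E_{k-1,l}o). \]
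The numbers $r,r'$ do not depend on $l$. Apply both sides of \eqref{web} to $o$, with the indices $k$ and $k-1$. The ultrametric inequality shows that, for $0\leq l\leq4$, the maximum is attained at least twice in each of the triples
\[ \mathrm{(I)}\quad s_l,\ \ r,\ \ (\epsilon/\theta)s_{l+1},\qquad\qquad \mathrm{(II)}\quad s_l,\ \ \mu_lr',\ \ \epsilon s_{l+1}. \]

Suppose that $s_l>r$ for some $0\le l\leq3$. By (I), $s_{l+1}=(\theta/\epsilon)s_l$ and $s_{l+2}=(\theta/\epsilon)s_{l+1}$. Then (II) gives $\mu_lr'=\theta s_l$ and $\mu_{l+1}r'=\theta s_{l+1}$. Dividing gives $\theta=\theta/\epsilon$, which is false. So $s_0,\dots,s_3\leq r$.

If $r>0$, then (I) gives $s_0=s_1=s_2=r$. Then (II) gives $\mu_0r'=r=\mu_1r'$, which is also false. Hence $r=s_0=0$. Thus $o$ is fixed by $X_0$, $E_{k,l}$ and $E_{k+1,l}$.

\smallskip\noindent\emph{Step 3: conclusion.}
Step 2 uses three indices $j$ for each of the two ratio functions $e^{\pm\chi}$. Let $I$ be the set of these indices. Given a finite set $S\subset A$, put
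\[ A_L=\langle S,\ m_j,\ E_{j,l},\ X_l\ :\ j\in I,\ |l|\leq L\rangle. \]
In a $\chi$-space for $A_L$, with $L$ large, Step 2 and \eqref{web} give a point $o$ fixed by all $X_l$ and $E_{k,l}$ with $|l|\leq L$. As $L$ grows, these elements generate every given element of $\Pi$. So for large $L$, the point $o$ is fixed by $E_j$ for $j\in I$, and by $sE_ks^{-1}$ for $s\in S$. All of these have $\chi\neq0$. By uniqueness of their fixed points, $o$ is fixed by $S$, by the $m_j$ and by the $E_{j,l}$. Lemma \ref{fix} now shows that $A_L$ has f.g.\ kernel.
\end{proof}

\begin{proposition}\label{one}
If $Z$ has type $(h,1)$ with $h\geq2$, or type $(h,3)$ with $h\geq1$, then $\I(Z)$ is $1$-good.
\end{proposition}

\begin{proof}
Type $(2,1)$ is Lemma \ref{genus2}. For the other types we apply Lemma \ref{good}(1).

For type $(h,1)$ with $h\geq3$, use $\mathcal A(Z;\partial Z)$. An arc determines a bounding pair that cobounds a pair of pants with $\partial Z$, and its bounding pair map is central in the stabilizer of the arc. The complement of an edge has type $(h-1,1)$ or $(h-2,3)$, so edge stabilizers are $0$-good by \eqref{zero}.

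For type $(h,3)$ with $h\geq2$, use $\mathcal A(Z;z_1,z_2)$. The curve around an arc forms a bounding pair with $z_3$, so vertex stabilizers are centered. The complement of an edge has type $(h-1,3)$.

For type $(1,3)$, use the graph of curves that do not separate $Z$, with an edge when two curves meet once. It is connected, because $\Mod(Z)$ is transitive on vertices and is generated by boundary twists and twists about one such curve and three curves meeting it once. Vertex stabilizers are $1$-good by Lemma \ref{column}. The stabilizer of an edge contains the bounding pair map given by $z_3$ and a curve around $z_1,z_2$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{pA}

We first use the complex of separating curves to treat generic characters. Then we use the symplectic group to pass to all characters.

\begin{proposition}\label{two}
The group $\I$ is $2$-good.
\end{proposition}

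\begin{proof}
The group $\I$ acts on the complex of separating curves, and the stabilizer of a simplex fixes each of its curves. That stabilizer is the image of the product of the groups $\I(Z)$ over the complementary pieces $Z$. We verify the hypotheses of Lemma \ref{good}(2)(b).

\smallskip\noindent\emph{Triangles.}
Three curves leave at most three pieces with one boundary component, and $g\geq4$. So either one such piece has genus at least 2, or another piece has positive genus. In both cases that piece contains a bounding pair.

\smallskip\noindent\emph{Edges.}
Let $Z_1,Z_2,Z_3$ be the pieces, where $Z_2$ is the middle one and has boundary curves $s,s'$. All three have positive genus. The product of their groups acts on the connected complex $\mathcal A(Z_2;s)$. Vertex stabilizers are centered, as in Proposition \ref{one}.

Edge stabilizers are $0$-good if $Z_1$ or $Z_3$ has genus at least 2. Otherwise $Z_2$ has genus at least 2. Then the complement of two arcs in $Z_2$ contains a bounding pair that cobounds a pair of pants with $s'$. By Lemma \ref{good}(1), the product is uniformly $1$-good, and so is its image.

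\smallskip\noindent\emph{Vertices.}
Let $s$ cut $\Sigma$ into $Z$ and $Z'$, where $Z$ has genus $k\geq g/2$. The group $A=\I(Z)\times\I(Z')$ acts on the simply connected complex $\mathcal A(Z;s)$, with centered vertex stabilizers.

If $k=2$, then $Z'$ has type $(2,1)$. In this case $\I(Z')$ is a $1$-good normal subgroup of every stabilizer.

If $k\geq3$, then the complement $Y$ of an edge has type $(k-1,1)$ or $(k-2,3)$. The group $\I(Y)$ is normal in the edge stabilizer, and it is $1$-good by Proposition \ref{one}. The complement of a triangle has type $(h,b)$ with $2h+b=2k-2\geq4$, so its group is $0$-good by \eqref{zero}.

In both cases $A$ is $2$-good by Lemma \ref{good}(2)(a). The stabilizer of $s$ is $A/\langle z\rangle$, where $z=(T_s,T_s^{-1})$ is central. Given a map from an f.p.\ group to this quotient, pull back the central extension. Adjoin a generator that commutes with $z$ and maps to an element of $A$ with $\tau\neq0$. For generic $\chi$, the resulting map to $A$ factors through an f.p.\ group $\Lambda$ with f.p.\ kernel. By Lemma \ref{elem}(2), the group $\Lambda/\nc z$ is as required.
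\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{C}, we may apply Proposition \ref{two} to the identity map of $\I$. This gives a finite set $\Phi\subset U\setminus\{0\}$ with the following property. If $\chi:U\to\Zz$ is nonzero on each element of $\Phi$, then the kernel of $\chi$ on $\I$ is a retract of an f.p.\ group. So this kernel is f.p., and $\pm\chi\in\Sigma^2(\I)$.

The group $\Sp(H)$ is Zariski dense in a connected algebraic group that acts irreducibly on $\Hom(U,\Rr)$. Hence every nonzero integral character has a translate that is nonzero on each element of $\Phi$. Thus $\Sigma^2(\I)$ contains all rational points of the character sphere.

The complement of $\Sigma^2(\I)$ is closed and invariant. Suppose that it contains a character $v$. If a simple root operator $E$ does not kill $v$, let $j$ be maximal with $E^jv\neq0$. The direction of $E^jv$ is the limit of the directions of $\exp(nE)v$, and $\exp(nE)\in\Sp(H)$. So $E^jv$ also lies in the complement. This operation raises the least height of a weight occurring in $v$. After finitely many steps, we find a highest weight vector in the complement. Its direction is rational, which is a contradiction.

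Therefore $\Sigma^2(\I)$ is the whole sphere, and $[\I,\I]$ is f.p. So is $\K$, which contains it with finite index.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{pB}

We descend the lower central series one cyclic factor at a time, using Lemma \ref{block} again.

\begin{lemma}\label{down}
Let $N<M$ be normal subgroups of $\I$, with $M<[\I,\I]$ and $\I/N$ nilpotent. Suppose that $M/N$ is infinite cyclic and central in $\I/N$. If $M$ is f.p., then so is $N$.
\end{lemma}

\begin{proof}
Let $t\in M$ generate $M/N$, and fix a finite symmetric generating set $S$ of $\I$. Since $t$ lies in the commutator subgroup of the f.g.\ nilpotent group $\I/N$, the word length of $t^n$ in $\I/N$ is $o(n)$.

We first show that $N$ is f.g. Choose a finite set $X\subset N$ with $M=\langle X,t\rangle$, and put $N_n=\langle t^jXt^{-j}:|j|\leq n\rangle$. These subgroups exhaust $N$. Choose $c\geq1$ such that $N_c$ contains $sXs^{-1}$ and $sts^{-1}t^{-1}$ for all $s\in S$. Then $sN_ns^{-1}\subset N_{n+c}$ for all $n$.

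Choose $\ell$ such that every $t^j$ with $|j|\leq\ell$ has length less than $\ell/c$ in $\I/N$. Write $t^{\pm\ell}=n_\pm w_\pm$, where $n_\pm\in N$ and $w_\pm$ are words of such length. Once $N_n$ contains $n_\pm$, we get $t^{\pm\ell}N_nt^{\mp\ell}\subset N_{n+\ell-1}$. So $N_{n+\ell}=N_{n+\ell-1}$ for all large $n$, and $N$ is f.g.

Now use the notation of Section \ref{norm} for the extension $N\to\I\to\I/N$. Define $J^{(n)}$ using the letters $t^{\pm1}$. Lemma \ref{orbit}, applied to $N\to M\to\Zz$, gives a bounded $J$ with $R=\bigcup J^{(n)}$. Since $t$ is central in $\I/N$, we have $\phi_s\phi_{t^{\pm1}}\sim\phi_{t^{\pm1}}\phi_s$ modulo a bounded subgroup, for each $s\in S$. By induction on $n$, there is $c'\geq1$ with $\phi_sJ^{(n)}\subset J^{(n+c')}$ for all $s$ and $n$.

Choose $\ell$ such that every $t^j$ with $|j|\leq\ell$ has length less than $\ell/c'$ in $\I/N$. Then the hypothesis of Lemma \ref{block} holds, and $R$ is bounded.
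\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The group $\gamma_2\I=[\I,\I]$ is f.p.\ by Section \ref{pA}. Refine the series $\gamma_2\I>\dots>\gamma_k\I$ to a central series with cyclic factors. Finite presentability passes down a finite factor, and it passes down an infinite factor by Lemma \ref{down}. So $\gamma_k\I$ is f.p. A subgroup of $\I$ containing $\gamma_k\I$ is an extension of an f.g.\ nilpotent group by $\gamma_k\I$, so it is f.p.\ as well.
\end{proof}

\end{document}
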